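# AF-Embeddings of C\*-Algebras of Zero-Dimensional Dynamical Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the crossed product of a totally disconnected compact metrizable space by $\mathbb Z^d$ embeds in an AF algebra if and only if it is stably finite, and that this happens exactly when no nonzero, nonnegative, integer valued continuous function is a coboundary. This settles the zero-dimensional case of a problem of Voiculescu. The same holds for commuting local homeomorphisms, with coboundaries formed by means of transfer operators, and hence for all row-finite higher rank graphs without sources. Both results follow from an embedding theorem for actions of amenable groups whose finitely generated subgroups have finite asymptotic dimension. We assume neither minimality, nor freeness, nor the existence of a faithful trace.

## 1. Introduction

A basic question about the C\*-algebra of a dynamical system is whether it can be placed inside an AF algebra. The subject began when Pimsner and Voiculescu [21] did this for irrational rotations. Soon afterwards Pimsner [20] dealt with an arbitrary homeomorphism of a compact metric space $X$: for $C(X)\rtimes\mathbb Z$, AF-embeddability, quasidiagonality and stable finiteness are each equivalent to the existence of periodic pseudo-orbits through every point. Voiculescu [30] asked for a corresponding result for two commuting homeomorphisms. His problem is also a test case for the question of Blackadar and Kirchberg [2], whether every separable stably finite nuclear C\*-algebra is quasidiagonal.

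Later work has gone in two directions. In the first there are no relations between generators to be respected. Brown [3], building on [29], treated one automorphism of an AF algebra, and Schafhauser [23] treated graph algebras. Kerr and Nowak [16] and Rainone [22] obtained weaker matricial approximations for actions of free groups.

In the second, relations are allowed but a faithful trace is present. After a partial result of Matui [19], Lin [18] proved that $C(X)\rtimes\mathbb Z^d$ embeds in a unital *simple* AF algebra exactly when there is an invariant probability measure of full support. The theorems of Tikuisis, White and Winter [27] and of Schafhauser [24] now give this in much greater generality. Clark, an Huef and Sims [5] characterized the quasidiagonal algebras of *cofinal* higher rank graphs by a condition on their coordinate matrices, and left the general case open.

A single wandering open set rules out a faithful trace, so these methods miss a large part of the problem. For non-cofinal graphs of rank two, sufficient conditions for stable finiteness are given in [13]. To our knowledge no characterization of any of the three properties was available, either for such graphs or for $\mathbb Z^2$ acting on the Cantor set.

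Here we give one. We prove (Theorem 9.1) that Pimsner's theorem extends to actions of $\mathbb Z^d$ on totally disconnected spaces. The criterion is the existence of finite pseudo-orbit models in which, perhaps surprisingly, the permutations are not required to commute. We then prove (Theorem 10.2) that the algebra of $d$ commuting local homeomorphisms of a totally disconnected space is AF-embeddable if and only if it is stably finite, if and only if no nonzero nonnegative function has the form $\sum_i(f_i-\mathscr L_if_i)$. Here the $f_i$ are integer valued and the $\mathscr L_i$ are the transfer operators. This removes both the cofinality and the rank restriction from the results of [5] (Corollary 10.3). All of these follow from one result (Theorem 8.1), in which the group may be any countable amenable group whose finitely generated subgroups have finite asymptotic dimension.

Exel and Vershik [10] describe irreversible systems through transfer operators, and they make a representation faithful by checking it on the coefficient algebra and tensoring the generator with the bilateral shift [10: 4.2, 5.5]. We tensor with an auxiliary dynamical system, which restores faithfulness as their shift does, but which also gives us room to repair the relations of the group. For $\mathbb Z^d$ the auxiliary algebra can be taken to be the fixed point algebra that [10] attaches to the doubling map of the torus.

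To repair the relations we build a bundle with connection over a classifying complex of the group, one skeleton at a time. The obstructions lie in K-theory. We keep all Chern–Weil integrals equal to zero on even-dimensional simplices, which forces the obstructions on odd-dimensional ones to vanish. The curvature is bounded in terms of the dimension alone, so slowly varying maps into the complex produce an exact cocycle in the limit.

Several ingredients have earlier sources. The first step is a lemma of Spielberg [26], used in the same way in [3]. The passage from small curvature to approximate representations comes from [6], the use of an infinite product of algebras to treat many bundles at once from [12], and obstruction theory for group actions on C\*-algebras from [14]. The auxiliary system is constructed as in the theory of dynamic asymptotic dimension [11].

We do not solve Voiculescu's problem for spaces of positive dimension. There we obtain only a sufficient condition, and we explain at the end of Section 9 why the criterion must change. Groups such as $\mathbb Z\wr\mathbb Z$ are also beyond our method.

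## 2. The algebras

Groups are countable and discrete, and AF algebras are separable. A C\*-algebra $A$ is *stably finite* if $A\otimes\mathcal K$ has no infinite projection. AF-embeddability implies quasidiagonality, which implies stable finiteness [4], and all three properties are invariant under stable isomorphism.

**2.1. Definition.** An action $\alpha$ of a group $G$ on a C\*-algebra $D$ is *ultramatricial* if there are finite dimensional C\*-subalgebras $D_1\subseteq D_2\subseteq\cdots$ whose union $D_\infty$ is dense and $\alpha$-invariant. We write $H_\alpha$ for the subgroup of $K_0(D)$ generated by the elements $x-K_0(\alpha_g)x$. We call $\alpha$ *incompressible* if
$$H_\alpha\cap K_0(D)^+=\{0\}.$$

The first example is $D=C_0(X)$, where $X$ is a second countable, locally compact, totally disconnected Hausdorff $G$-space, and $D_\infty$ consists of the locally constant functions of compact support.

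The second example comes from irreversible systems. Let $T=(T_1,\dots,T_d)$ be commuting local homeomorphisms from such a space $X$ to itself, and put $T^n=T_1^{n_1}\cdots T_d^{n_d}$. We denote by $C^*(X,T)$ the C\*-algebra of the Deaconu–Renault groupoid
$$\Gamma=\{(x,m-n,y): m,n\in\mathbb N^d,\ T^mx=T^ny\}.$$
For one covering map of a compact space this is the algebra of [10: Section 9]. As in [10: Section 8] we have the unnormalized transfer operators
$$\mathscr L_i(f)(x)=\sum_{T_iy=x}f(y). \tag{2.2}$$
They commute with each other and map $C_c(X,\mathbb Z)$ into itself. In Section 10 we will see that $C^*(X,T)$ is stably isomorphic to the crossed product of an ultramatricial action of $\mathbb Z^d$.

**2.3. Definition.** A finitely generated group has *asymptotic dimension at most $\delta$* if, for every $m$, it is covered by $\delta+1$ families of nonempty sets of uniformly bounded diameter, distinct members of the same family being at distance greater than $m$ in a word metric. A group has *locally finite asymptotic dimension* if each of its finitely generated subgroups has finite asymptotic dimension.

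Abelian groups, virtually polycyclic groups, solvable Baumslag–Solitar groups and the lamplighter group all have this property (see [1]).

## 3. Preliminaries

We first dispose of the easy implication, which is well known (see [3], [22]).

**3.1. Proposition.** *If $\alpha$ is ultramatricial and $D\rtimes G$ is stably finite, then $\alpha$ is incompressible.*

*Proof.* Let $p$ be a projection over $D$ with $[p]\in H_\alpha$. Then there are projections $p_i$ over $D$ and $g_i\in G$ with
$$[p]+\sum_i[p_i]=\sum_i[\alpha_{g_i}(p_i)].$$
Since $D$ has cancellation, $p\oplus\bigoplus p_i$ is equivalent to $\bigoplus\alpha_{g_i}(p_i)$. Over the crossed product the latter is equivalent to $\bigoplus p_i$. Hence $p=0$. ∎

Adjoining a unit to $D$ does not change $H_\alpha$, and a positive element of $K_0(D^+)$ which lies in $K_0(D)$ is positive there. Since $D\rtimes G\subseteq D^+\rtimes G$, we may prove the converse under the following assumptions, which remain in force through Section 7.

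**3.2. Standing Hypotheses.**

(i) $G$ is amenable and has locally finite asymptotic dimension.

(ii) $D$ is unital and $\alpha$ is ultramatricial, with $1\in D_1$.

(iii) $\alpha$ is incompressible.

**3.3. Lemma** (cf. [26]). *There are a unital AF algebra $B=\overline{\bigcup_r B_r}$, with $1\in B_1\subseteq B_2\subseteq\cdots$ finite dimensional, and a unital injective \*-homomorphism $\phi:D\to B$, such that $\phi(D_\infty)\subseteq\bigcup_rB_r$ and $K_0(\phi\circ\alpha_g)=K_0(\phi)$ for all $g$.*

*Proof.* Let $V=(K_0(D)/H_\alpha)\otimes\mathbb Q$. By (3.2.iii), no nonzero element of $K_0(D)^+$ becomes zero in $V$. So the image of $K_0(D)^+$ generates a cone containing no line, and Zorn's lemma enlarges this cone to a total order on $V$. The image of $[1]$ is an order unit.

A countable totally ordered abelian group is a dimension group. By [8] and [9] there are $B$ and $\phi$, with $\phi(D_\infty)\subseteq\bigcup B_r$, such that $K_0(\phi)$ is the natural map to $V=K_0(B)$. As $\phi$ kills no nonzero projection, it is injective. ∎

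We fix $B$ and $\phi$ from now on. We will need projections with prescribed real traces, and we get them from one more tensor factor.

**3.4. Definition.** A *scalar algebra* is a unital AF algebra $F$ with a tracial state which maps $K_0(F)$ order isomorphically onto a countable $\mathbb Q$-subspace of $\mathbb R$. To *enlarge* $F$ is to embed it unitally in another scalar algebra. A *block algebra* over $F$ is a finite direct sum of nonzero corners of matrix algebras over $F$.

We use two kinds of enlargement. One is $F\to F\otimes M_N$. The other, available by [8] and [9], adjoins countably many given real numbers to $K_0(F)$. An enlargement of $F$ enlarges every block algebra in the obvious way. Each summand of a block algebra has a unique tracial state, which determines projections up to unitary equivalence.

By a *trace* we mean any bounded tracial functional. Let $\psi$ be a unital \*-homomorphism from a finite dimensional C\*-algebra $D'$ to $B_r\otimes F$. Its relative commutant
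$$C=(B_r\otimes F)\cap\psi(D')'$$
is a block algebra, and its formation commutes with enlargements. Indeed, its summands are isomorphic to the nonzero corners given by $\psi(e)(q\otimes1)$, where $q$ is a minimal central projection of $B_r$ and $e$ is a chosen minimal projection in a summand of $D'$. The functionals
$$x\mapsto t(\psi(b)x),\qquad b\in D',\ t\text{ a trace on }B_r\otimes F, \tag{3.5}$$
are traces on $C$, and they span the space of all traces on $C$.

**3.6. Lemma.** *Let $\mathcal C=\prod_iC_i$ be the C\*-product of a family of block algebras. Then $K_1(\mathcal C)=0$, and an element of $K_0(\mathcal C)$ which is annihilated by every trace of every $C_i$ is zero.*

*Proof.* We have $M_N(\mathcal C)=\prod_iM_N(C_i)$. Every unitary in a unital AF algebra has the form $e^{ih}e^{ik}$ with $h,k$ self-adjoint of norm at most $\pi$. The same therefore holds in $M_N(\mathcal C)$. Two projections in $M_N(\mathcal C)$ with the same traces are unitarily equivalent in each coordinate, and hence in the product. ∎

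## 4. Faithful representations from cocycles

In this section we describe the form our embedding will take. When $Z$ is a point and $G=\mathbb Z$, the next result is the tensoring with the bilateral shift used in [10: 5.4, 5.5].

Let $Z$ be a nonempty compact $G$-space and $E$ a unital C\*-algebra. Suppose we are given unital injective \*-homomorphisms $\psi_z:D\to E$, depending continuously on $z\in Z$ in the point-norm topology, and a continuous map $w:G\times Z\to U(E)$, such that
$$w(gh,z)=w(g,hz)\,w(h,z),\qquad w(g,z)\,\psi_z(b)\,w(g,z)^*=\psi_{gz}(\alpha_g(b)). \tag{4.1}$$

**4.2. Proposition.** *In this situation $D\rtimes G$ embeds in $E\otimes(C(Z)\rtimes G)$.*

*Proof.* Identify the latter algebra with $C(Z,E)\rtimes G$, and let $u_g$ be its canonical unitaries. Put $\psi(b)(z)=\psi_z(b)$ and $W_g=u_g\,w(g,\cdot)$. By (4.1) we have $W_gW_h=W_{gh}$ and $W_g\psi(b)W_g^*=\psi(\alpha_g(b))$.

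The resulting \*-homomorphism on $D\rtimes G$ intertwines the canonical conditional expectations onto $D$ and $C(Z,E)$, and it is injective on $D$. The expectation onto $D$ is faithful because $G$ is amenable, so the homomorphism is injective. ∎

## 5. Connections

Our goal in this section is to extend infinitely many bundles from the boundary of a simplex to its interior, with uniform estimates.

Maps and forms on a closed simplex are called *smooth* if they are smooth up to the boundary. A family of these, with values in C\*-algebras $C_i$, is *bounded* if the derivatives of each order are bounded independently of $i$. By Taylor's formula, a bounded family is the same thing as one smooth map or form with values in $\prod_iC_i$.

**5.1. Definition.** Let $C$ be a unital C\*-algebra. A *$C$-bundle* over a simplicial complex consists of a smooth skew-adjoint $C$-valued 1-form $a_\sigma$ on each simplex $\sigma$, and a smooth map $h_{\sigma\tau}:\tau\to U(C)$ for each face $\tau\subseteq\sigma$. These must satisfy $h_{\sigma\sigma}=1$ and
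$$h_{\sigma\tau}h_{\tau\rho}=h_{\sigma\rho}\ \text{ on }\rho,\qquad a_\sigma|_\tau=h_{\sigma\tau}a_\tau h_{\sigma\tau}^*-(dh_{\sigma\tau})h_{\sigma\tau}^*.$$

Thus the $h_{\sigma\tau}$ glue the spaces $\sigma\times C$ into a bundle of right $C$-modules, and $d+a_\sigma$ is a unitary connection on it. Its curvature is $R_\sigma=da_\sigma+a_\sigma\wedge a_\sigma$. For an oriented simplex of dimension $2l>0$ and a trace $t$ on $C$ we put
$$\gamma_t(\sigma)=\frac1{l!}\Big(\frac{i}{2\pi}\Big)^l\int_\sigma t(R_\sigma^l).$$
This number is real when $t$ is positive.

A $C$-bundle over the sphere $\partial\Delta^j$, $j\ge2$, has a clutching function $u:S^{j-2}\to U(C)$, which we normalize to be $1$ at a base point. We call the resulting element of
$$K_1\big(C_0(\mathbb R^{j-2})\otimes C\big)\cong K_{j-1}(C)$$
the *class* of the bundle. The following facts are standard.

**5.2. Lemma.**

(i) *Smooth $C$-valued forms on the proper faces of a simplex which are compatible under restriction extend to a smooth form on the simplex.*

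(ii) *If a $C$-bundle over a finite complex is topologically trivial, there are smooth maps $s_\sigma:\sigma\to U(C)$ with $s_\sigma=h_{\sigma\tau}s_\tau$ on each face $\tau$.*

(iii) *For a $C$-bundle over $\partial\Delta^{2l+1}$, $l\geq1$, the value of a trace $t$ on its class is, up to sign, $\sum_\sigma\gamma_t(\sigma)$. The sum is over the coherently oriented faces of dimension $2l$.*

*Proof.* Part (i) is the extension lemma for simplicial forms [7: Chapter 2]. Its proof is by linear formulas and applies to Banach space values.

For (ii), approximate a continuous unitary section one simplex at a time, using (i) near the boundary of each simplex. This gives a smooth invertible section, whose unitary polar part is as required. The same argument smooths isomorphisms of bundles.

Part (iii) is the Chern–Weil theorem (see [25] for C\*-algebra coefficients). The usual proof applies to our piecewise smooth connections. By transgression and Stokes' theorem the sum does not depend on the forms $a_\sigma$, so it depends only on the topological bundle, and it is additive. By Bott periodicity it then suffices to consider bundles of the form $(V\otimes pC^n)\oplus(\mathbb C^N\otimes(1-p)C^n)$, where $V$ is a vector bundle of rank $N$ and $p\in M_n(C)$ is a projection. For these it is the classical formula for the Chern character. ∎

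We can now prove the result on which everything else rests.

**5.3. Proposition.** *Let $\mathcal C=\prod_iC_i$ be a countable product of block algebras over $F$, and consider a $\mathcal C$-bundle over $\partial\Delta$, where $\Delta=\Delta^j$ and $j\ge2$. If $j$ is odd, assume that $\gamma_t(\sigma)=0$ for every face $\sigma$ of dimension $j-1$ and every trace $t$ of every $C_i$.*

*Then, after enlarging $F$, the bundle extends to $\Delta$. If $j$ is even, the extension may be chosen with $\gamma_t(\Delta)=0$ for every trace $t$ of every $C_i$.*

*Proof.* The class of the bundle is zero. For even $j$ this is because $K_1(\mathcal C)=0$, and for odd $j$ it follows from (5.2.iii) and (3.6).

So $u\oplus1_{N-1}$ is null-homotopic for some $N$, where $u$ is the clutching function. Now $u\otimes1_N$ is a product of $N$ conjugates of $u\oplus 1_{N-1}$ by permutation matrices, so it too is null-homotopic. After replacing $F$ by $F\otimes M_N$, the bundle is topologically trivial.

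Choose $s_\sigma$ as in (5.2.ii) and put $h_{\Delta\sigma}=s_\sigma^*$. The forms
$$h_{\Delta\sigma}a_\sigma h_{\Delta\sigma}^*-(dh_{\Delta\sigma})h_{\Delta\sigma}^*$$
are compatible, so they extend to a skew-adjoint form $a$ on $\Delta$. Multiplying by a cut-off function, we may assume that $a$ vanishes on a closed ball $O$ in the interior of $\Delta$. This extends the bundle.

Now let $j=2l$, and let $t$ range over the tracial states of all the summands of all the $C_i$. The real numbers $\gamma_t=\gamma_t(\Delta)$ are countable in number. They are bounded in absolute value by some integer $M\geq1$, because the curvature is a continuous form with values in $\mathcal C$. After an enlargement of $F$ there are therefore orthogonal projections $p_+,p_-\in\mathcal C$ with
$$t(p_+)=\max(-\gamma_t,0)/M,\qquad t(p_-)=\max(\gamma_t,0)/M$$
for all such $t$.

Let $\chi$ be a smooth function which is $0$ near the centre of $O$ and $1$ near the closure of $\Delta\setminus O$. Regard a smooth map $\beta:S^{2l-1}\to U(l)$ as a function which is constant along the rays from the centre of $O$. The connection form $-\chi\,(d\beta)\beta^*$ is flat outside $O$. Its Chern–Weil integral over $O$, taken with the unnormalized trace of $M_l$, is the top Chern character number of the bundle on $S^{2l}$ clutched by $\beta$. By Bott's theorem every integer occurs in this way. Choose $\beta_\pm$ giving the values $\pm lM$.

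Replace $F$ by $F\otimes M_l$ and set
$$g=p_+\otimes\beta_++p_-\otimes\beta_-+(1-p_+-p_-)\otimes1,$$
$$a'=gag^*-\chi\,(dg)g^*,\qquad h'_{\Delta\sigma}=g\,h_{\Delta\sigma}.$$
The form $a'$ is smooth, since $a$ and $\chi$ vanish near the only singularity of $g$. So these data give another extension.

Outside $O$ the form $a'$ is a gauge transform of $a$, and it contributes $\gamma_t$ to the new integral. Over $O$ it contributes $M\,t(p_+)-M\,t(p_-)=-\gamma_t$, the trace of $M_l$ now being normalized. The total is zero. ∎

## 6. An equivariant bundle

Let $\Sigma$ be Milnor's infinite join of copies of $G$. Its vertices are the pairs $(n,g)$ with $n\ge1$ and $g\in G$. Its simplices are the finite nonempty sets of vertices with distinct first coordinates. Ordering vertices by their first coordinate identifies each $j$-simplex with $\Delta^j$. The group acts by left translation of the second coordinate. This action is free on simplices and respects these identifications.

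For a vertex $v=(n,g)$ and a simplex $\sigma$ put
$$D_v=\alpha_g(D_n),\qquad D_\sigma=\bigcap_{v\in\sigma}D_v.$$
These are unital finite dimensional subalgebras of $D_\infty$. We have $D_{g\sigma}=\alpha_g(D_\sigma)$, and $D_\sigma\subseteq D_\tau$ when $\tau\subseteq\sigma$.

**6.1. Proposition.** *There are a unital AF algebra $E$, an $E$-bundle over $\Sigma$, and unital injective \*-homomorphisms $\phi_\sigma:D_\sigma\to E$, such that*

(i) *$a_\sigma$ commutes with $\phi_\sigma(b)$, and $h_{\sigma\tau}\phi_\tau(b)=\phi_\sigma(b)h_{\sigma\tau}$, for all $b\in D_\sigma$;*

(ii) *$\phi_{g\sigma}\circ\alpha_g=\phi_\sigma$, $a_{g\sigma}=a_\sigma$ and $h_{g\sigma,g\tau}=h_{\sigma\tau}$, for all $g\in G$;*

(iii) *for each $j$, the $a_\sigma$ and the $h_{\sigma\tau}$ with $\dim\sigma=j$ form bounded families.*

*Proof.* We work one skeleton at a time, with $E=B\otimes F$, where the scalar algebra $F$ is enlarged finitely many times at each step. At the end $F$ is replaced by the inductive limit of all these algebras, which is AF. At each step it is enough to treat one simplex from each orbit and to define the rest by (ii).

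We carry along one further condition.

(iv) The data attached to $\sigma$ take values in $B_{r(\sigma)}\otimes F$ for some index $r(\sigma)$, constant on orbits. If $\dim\sigma=2l>0$, then
$$\int_\sigma t\big(\phi_\sigma(b)R_\sigma^l\big)=0$$
for all $b\in D_\sigma$ and all traces $t$ on $B_{r(\sigma)}\otimes F$.

Traces restrict to traces, so (iv) survives an increase of $r(\sigma)$ and an enlargement of $F$.

For a vertex $v=(n,g)$ let $\phi_v$ be the restriction of $\phi\circ\alpha_g^{-1}$ to $D_v$.

For an edge $\sigma=\{v,v'\}$, the restrictions of $\phi_v$ and $\phi_{v'}$ to $D_\sigma$ induce the same map into $K_0(B)$, by (3.3). They are therefore unitarily equivalent in $B_r$ for large $r$. Put $\phi_\sigma=\phi_v|_{D_\sigma}$, $a_\sigma=0$ and $h_{\sigma v}=1$, and let $h_{\sigma v'}$ be a unitary implementing the equivalence.

Now let $j\ge2$, and let $\sigma$ run through representatives of the orbits of $j$-simplices. Choose $r(\sigma)\ge r(\tau)$ for all proper faces $\tau$. Let $\phi_\sigma$ be the restriction to $D_\sigma$ of $\phi_v$, where $v$ is the first vertex of $\sigma$, and put
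$$C_\sigma=(B_{r(\sigma)}\otimes F)\cap\phi_\sigma(D_\sigma)'.$$
Since $\partial\sigma$ is connected, (i) shows that for each proper face $\tau$ there is a unitary $y_{\sigma\tau}\in B_{r(\sigma)}\otimes F$ with
$$y_{\sigma\tau}\phi_\tau(b)y_{\sigma\tau}^*=\phi_\sigma(b),\qquad b\in D_\sigma.$$

Again by (i), the forms $y_{\sigma\tau}a_\tau y_{\sigma\tau}^*$ and the maps $y_{\sigma\tau}h_{\tau\rho}y_{\sigma\rho}^*$ take values in $C_\sigma$. They define a $C_\sigma$-bundle over $\partial\sigma$. By (iii), these bundles together form one bundle over $\partial\Delta^j$ with coefficients in $\mathcal C=\prod_\sigma C_\sigma$.

Suppose that $j=2l+1$. For a face $\tau$ of dimension $2l$, an element $b\in D_\sigma$ and a trace $t$ on $B_{r(\sigma)}\otimes F$, condition (iv) gives
$$\int_\tau t\big(\phi_\sigma(b)\,y_{\sigma\tau}R_\tau^l\,y_{\sigma\tau}^*\big)=\int_\tau t\big(\phi_\tau(b)R_\tau^l\big)=0.$$
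By (3.5) this is the hypothesis of (5.3).

So for every $j\geq2$ we may apply (5.3). Let $a_\sigma$ and $\tilde h_{\sigma\tau}$ be the $\sigma$-components of the extension it provides, and put $h_{\sigma\tau}=\tilde h_{\sigma\tau}y_{\sigma\tau}$. The identities of (5.1) follow from those for the extension. Condition (i) holds because $a_\sigma$ and $\tilde h_{\sigma\tau}$ take values in $C_\sigma$. Condition (iii) holds because the extension is smooth with values in the product. For even $j$, condition (iv) follows from the last assertion of (5.3) together with (3.5). ∎

From here on we need only the parallel transport of this bundle. We regard points of $\Sigma$ as finitely supported probability vectors on the set of vertices, with the $\ell^1$ norm. If $x$ has support $\sigma(x)$, we write $D_x=D_{\sigma(x)}$ and $\phi_x=\phi_{\sigma(x)}$.

Suppose that $x$ and $y$ lie in a common simplex $\sigma$. Let $P_\sigma(y,x)\in U(E)$ be the parallel transport of $d+a_\sigma$ along the segment from $x$ to $y$, and put
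$$P(y,x)=h_{\sigma,\sigma(y)}(y)^*\,P_\sigma(y,x)\,h_{\sigma,\sigma(x)}(x).$$
By (5.1) this does not depend on $\sigma$.

**6.2. Corollary.** *There are constants $1\le\kappa_0\le\kappa_1\le\cdots$ such that*

(i) *$P(gy,gx)=P(y,x)$ and $\phi_{gx}\circ\alpha_g=\phi_x$;*

(ii) *$P(y,x)\phi_x(b)P(y,x)^*=\phi_y(b)$ for $b\in D_x\cap D_y$;*

(iii) *if $x,y,z$ lie in a simplex of dimension at most $j$, then*
$$\|P(z,y)P(y,x)-P(z,x)\|\le\kappa_j\min\big(\|x-y\|_1,\|y-z\|_1\big).$$

*Proof.* Part (i) follows from (6.1.ii). Part (ii) follows from (6.1.i), applied to $\sigma=\sigma(x)\cup\sigma(y)$.

By (6.1.iii) there is $\kappa_j$ such that $\|R_\sigma(\xi,\eta)\|\le\kappa_j\|\xi\|_1\|\eta\|_1$ whenever $\dim\sigma\le j$. The holonomy of a unitary connection around a triangle differs from $1$ by at most the integral of the norm of the curvature over the triangle. Here that integral is at most $\frac12\kappa_j\|x-y\|_1\|y-z\|_1$, and both norms are at most $2$. ∎

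## 7. Asymptotic dimension

In this section we construct the auxiliary system. Choose finite symmetric sets $1\in S_1\subseteq S_2\subseteq\cdots$ with union $G$. Choose integers $\delta_1\le\delta_2\le\cdots$ such that the group generated by $S_k$ has asymptotic dimension at most $\delta_k$. Put $j_k=\delta_k+\delta_{k+1}+1$.

**7.1. Lemma.** *There are a minimal compact metrizable $G$-space $Z$ and locally constant maps $f_k:Z\to\Sigma$ such that, for all $k$ and $z$,*

(i) *$D_k\subseteq D_{f_k(z)}$;*

(ii) *the points $s^{-1}f_k(sz)$ and $s^{-1}f_{k+1}(sz)$, $s\in S_k$, all lie in one simplex of dimension at most $j_k$;*

(iii) *$\|s^{-1}f_k(sz)-f_k(z)\|_1\le2^{-k}/\kappa_{j_k}$ for $s\in S_k$.*

*Proof.* We first construct such maps on $G$ itself, by induction on $k$.

Let $\operatorname{dist}(x,y)$ be the word length of $xy^{-1}$ with respect to $S_k$, which may be infinite. Choose an integer $m$ with $2(\delta_k+1)/m\le2^{-k}/\kappa_{j_k}$. Apply (2.3) in each right coset of the group generated by $S_k$, using translates of one cover. We obtain families $\mathcal U^0,\dots,\mathcal U^{\delta_k}$ of uniformly bounded sets which cover $G$, distinct members of one family being at distance greater than $2m$.

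For each of these sets $U$ pick a point $o_U\in U$, and put
$$\lambda_U(x)=\max\big(0,\,m-\operatorname{dist}(x,U)\big),\qquad\Lambda(x)=\sum_{i}\sum_{U\in\mathcal U^i}\lambda_U(x)\ge m.$$
There is a finite set $K\subseteq G$ which contains $xo_U^{-1}$ whenever $\lambda_U(x)>0$.

Since $D_\infty$ is invariant, we may choose integers $n_0<\dots<n_{\delta_k}$, larger than all those used at earlier stages, such that $D_k\subseteq\alpha_g(D_{n_0})$ for all $g\in K$. Define
$$\tilde f_k(x)=\sum_{i=0}^{\delta_k}\ \sum_{U\in\mathcal U^i}\frac{\lambda_U(x)}{\Lambda(x)}\,\big(n_i,\,xo_U^{-1}\big).$$
The map $\tilde f_k$ takes finitely many values, and $D_k\subseteq D_{\tilde f_k(x)}$ for all $x$.

For $s\in S_k$, the point $s^{-1}\tilde f_k(sx)$ is given by the same formula with the weights $\lambda_U(sx)/\Lambda(sx)$ and the same vertices. For fixed $x$, each family contains at most one set $U$ such that $\lambda_U(sx)>0$ for some $s\in S_k$. Hence all the points $s^{-1}\tilde f_k(sx)$ lie in a simplex with at most $\delta_k+1$ vertices.

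Moreover $|\lambda_U(sx)-\lambda_U(x)|\le1$, so
$$\|s^{-1}\tilde f_k(sx)-\tilde f_k(x)\|_1\le2(\delta_k+1)/m.$$
Different stages use different first coordinates, so the simplices for $k$ and $k+1$ span a simplex. Thus the $\tilde f_k$ satisfy (i)–(iii).

Let $V_k$ be the finite range of $\tilde f_k$. Let $G$ act on the compact space $\big(\prod_kV_k\big)^G$ by $(gz)(x)=z(xg)$, and let $f_k(z)$ be the $k$-th component of $z(1)$. Conditions (i)–(iii) are closed conditions on $z$, and they hold on the orbit of the point $(\tilde f_k)_k$. Take for $Z$ any minimal subset of the closure of this orbit. ∎

**7.2. Lemma.** *The algebra $C(Z)\rtimes G$ is AF-embeddable.*

*Proof.* Since $G$ is amenable and $Z$ is minimal, there is an invariant probability measure of full support, and hence a faithful tracial state. The algebra is separable and nuclear, so this trace is amenable, and it satisfies the UCT by [28]. By [24: Theorem A], a separable exact C\*-algebra which satisfies the UCT and has a faithful amenable tracial state embeds in an AF algebra. ∎

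When $G=\mathbb Z^d$ one may use covers by shifted cubes, with base points, which are periodic under $2^n\mathbb Z^d$ for suitable $n$. Then $Z$ can be taken to be the dyadic odometer. The algebra $C(Z)\rtimes\mathbb Z^d$ is a tensor power of the Bunce–Deddens algebra, and is the fixed point algebra of the gauge action for the doubling map of $\mathbb T^d$. In this case (7.2) already follows from [20].

## 8. The embedding

We now put the pieces together.

**8.1. Theorem.** *Let $G$ be a countable amenable group of locally finite asymptotic dimension, and let $\alpha$ be an ultramatricial action of $G$ on $D$. The following are equivalent:*

(i) *$D\rtimes G$ embeds in an AF algebra;*

(ii) *$D\rtimes G$ is quasidiagonal;*

(iii) *$D\rtimes G$ is stably finite;*

(iv) *$\alpha$ is incompressible.*

*Proof.* By (3.1) only (iv)⇒(i) needs proof, and we may assume (3.2). Take $E$ from (6.1), and $Z$ and the $f_k$ from (7.1). By (4.2) and (7.2) it suffices to produce $\psi$ and $w$ satisfying (4.1), since a tensor product of AF algebras is AF.

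Define locally constant maps $v_k:Z\to U(E)$ by $v_1=1$ and
$$v_{k+1}(z)=P\big(f_{k+1}(z),f_k(z)\big)\,v_k(z).$$
For $b\in D_k$ put
$$\psi_z(b)=v_k(z)^*\,\phi_{f_k(z)}(b)\,v_k(z).$$
By (7.1.i) and (6.2.ii) this is unchanged when $k$ is increased. So $\psi_z$ is a unital isometric \*-homomorphism on $D_\infty$, and it extends to $D$. The map $z\mapsto\psi_z(b)$ is locally constant for $b\in D_\infty$, hence continuous for all $b$.

For $g\in S_k$ define the locally constant function
$$w_k(g,z)=v_k(gz)^*\,P\big(g^{-1}f_k(gz),f_k(z)\big)\,v_k(z).$$
We claim that $w_k(g,\cdot)$ converges uniformly. Write
$$x=f_k(z),\quad x'=f_{k+1}(z),\quad y=g^{-1}f_k(gz),\quad y'=g^{-1}f_{k+1}(gz).$$
By (6.2.i) we have $v_{k+1}(gz)=P(y',y)\,v_k(gz)$, and therefore
$$\|w_{k+1}(g,z)-w_k(g,z)\|=\|P(y',x')P(x',x)-P(y',y)P(y,x)\|.$$
The four points lie in a simplex of dimension at most $j_k$. Comparing both products with $P(y',x)$ by (6.2.iii), and then using (7.1.iii), we see that the last norm is at most
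$$\kappa_{j_k}\big(\|x'-y'\|_1+\|x-y\|_1\big)\le2^{1-k}.$$
This proves the claim. Let $w(g,z)$ be the limit, which is unitary and continuous in $z$.

Next let $g,h,gh\in S_k$, and put
$$x=f_k(z),\quad y=h^{-1}f_k(hz),\quad y''=(gh)^{-1}f_k(ghz).$$
By (6.2.i),
$$w_k(g,hz)\,w_k(h,z)=v_k(ghz)^*\,P(y'',y)P(y,x)\,v_k(z).$$
By (6.2.iii) and (7.1) this is within $2^{-k}$ of $w_k(gh,z)$. In the limit we obtain the first identity in (4.1).

Finally let $b\in D_\infty$ and $g\in G$. Take $k$ so large that $g\in S_k$ and $b,\alpha_g(b)\in D_k$. Let $x=f_k(z)$ and $y=g^{-1}f_k(gz)$. Then $b\in D_x$, and also $b\in\alpha_g^{-1}(D_{f_k(gz)})=D_y$. By parts (ii) and (i) of (6.2),
$$P(y,x)\,\phi_x(b)\,P(y,x)^*=\phi_y(b)=\phi_{f_k(gz)}(\alpha_g(b)).$$
It follows that $w_k(g,z)\psi_z(b)w_k(g,z)^*=\psi_{gz}(\alpha_g(b))$. Letting $k\to\infty$, and using the density of $D_\infty$, we obtain the second identity in (4.1). ∎

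## 9. Totally disconnected spaces

Our first application is to Voiculescu's problem. For $G=\mathbb Z$, condition (v) below is Pimsner's. For free groups it is the residual finiteness studied in [16] and [22], where its relation to (iv) also appears.

**9.1. Theorem.** *Let $G$ be $\mathbb Z^d$, or any countable amenable group of locally finite asymptotic dimension, acting on a totally disconnected compact metrizable space $X$. The following are equivalent:*

(i) *$C(X)\rtimes G$ embeds in an AF algebra;*

(ii) *$C(X)\rtimes G$ is quasidiagonal;*

(iii) *$C(X)\rtimes G$ is stably finite;*

(iv) *a finite sum $\sum_s(f_s-f_s\circ s)$, with $s\in G$ and $f_s\in C(X,\mathbb Z)$, is nonnegative only if it is zero;*

(v) *for every finite clopen partition $\mathcal P$ of $X$ and every finite $S\subseteq G$, there are a finite set $Y$, a map $\zeta:Y\to X$ whose range meets every atom of $\mathcal P$, and permutations $\pi_s$ of $Y$, $s\in S$, such that $\zeta(\pi_sy)$ and $s\zeta(y)$ always lie in the same atom.*

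*No relations are imposed on the permutations in (v).*

*Proof.* Since $K_0(C(X))=C(X,\mathbb Z)$ with the pointwise order, the first four conditions are equivalent by (8.1).

Assume (iv), and let $\mathcal Q$ be the partition generated by $\mathcal P$ and the $s^{-1}\mathcal P$, $s\in S$. The functions $1_A-1_{s^{-1}A}$, for $A\in\mathcal P$ and $s\in S$, span a subspace of $\mathbb Q^{\mathcal Q}$ which contains no nonzero nonnegative vector. By linear programming duality, this subspace is annihilated by a vector $(m_Q)_{Q\in\mathcal Q}$ of strictly positive integers.

Choose $Y$ and $\zeta$ so that exactly $m_Q$ points are sent into each $Q\in\mathcal Q$. Then $\zeta^{-1}(s^{-1}A)$ and $\zeta^{-1}(A)$ have the same size. Let $\pi_s$ map the first set onto the second, for each $A\in\mathcal P$. This gives (v).

Conversely assume (v), and let $f=\sum_{s\in S}(f_s-f_s\circ s)\ge0$. Choose $\mathcal P$ so that $f$ and the $f_s$ are constant on its atoms. Then
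$$\sum_{y}f(\zeta y)=\sum_s\sum_y\big(f_s(\zeta y)-f_s(\zeta\pi_sy)\big)=0.$$
Since $\zeta$ meets every atom, $f=0$. ∎

The crossed product of a factor of $X$ is a subalgebra of $C(X)\rtimes G$. So (9.1) also gives a sufficient condition for spaces of any dimension, namely being a factor of a totally disconnected system which satisfies (iv).

In positive dimension, however, pseudo-orbits do not suffice. Let $\mathbb Z^2$ act on its own compactification by the circle of directions. The metric version of (v) holds, because the points which leave a large box can be led back to it in small steps along the circle, which is fixed pointwise. But the crossed product is the algebra of order zero pseudodifferential operators on $\mathbb T^2$. Matrix algebras over it contain Fredholm operators of nonzero index, so it is not stably finite.

## 10. Local homeomorphisms and higher rank graphs

We now return to the irreversible systems of Section 2. Thus $T_1,\dots,T_d$ are commuting local homeomorphisms of a second countable, locally compact, totally disconnected Hausdorff space $X$. With the transfer operators (2.2) we form the group
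$$N=\sum_{i=1}^d(1-\mathscr L_i)\,C_c(X,\mathbb Z).$$

**10.1. Lemma.** *The algebra $C^*(X,T)$ is stably isomorphic to $D\rtimes\mathbb Z^d$ for an ultramatricial action $\alpha$. This action is incompressible if and only if $N$ contains no nonzero nonnegative function.*

*Proof.* Let $\mathcal R$ be the skew product of $\Gamma$ by its canonical $\mathbb Z^d$-valued cocycle. Put $D=C^*(\mathcal R)$, and let $\alpha$ be induced by translation. By [15], $D\rtimes\mathbb Z^d\cong C^*(X,T)\otimes\mathcal K$.

Concretely, $\mathcal R$ is an equivalence relation on $X\times\mathbb Z^d$. For $n\in\mathbb Z^d$ consider the local homeomorphism
$$q_n:X\times\{p:p\le n\}\to X,\qquad q_n(x,p)=T^{n-p}x.$$
Then $\mathcal R$ is the increasing union of the open subrelations $\mathcal R_n=\{(u,v):q_nu=q_nv\}$.

Let $D_\infty$ be the algebra of locally constant functions of compact support on $\mathcal R$. It is dense, invariant and of countable dimension. Any finite subset of it is supported in the restriction of some $\mathcal R_n$ to a compact open set $Y$. We may partition $q_n(Y)$ into compact open sets over which $q_n|_Y$ is a trivial finite covering. The given functions then become locally constant matrix valued functions, and so they generate a finite dimensional \*-algebra. Hence $\alpha$ is ultramatricial.

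A projection $e$ over $D_\infty$ which is supported in $\mathcal R_n$ has a rank function
$$\operatorname{rk}_n(e)(x)=\sum_{q_nu=x}\operatorname{Tr}e(u,u).$$
This is a nonnegative element of $C_c(X,\mathbb Z)$, and it is nonzero unless $e=0$. Equivalent projections have the same rank function for large $n$. Increasing the $i$-th coordinate of $n$ by one applies $\mathscr L_i$ to the rank function, and translating $e$ and $n$ together leaves it unchanged.

So rank induces a homomorphism $K_0(D)\to C_c(X,\mathbb Z)/N$ which vanishes on $H_\alpha$. If $H_\alpha$ contains the class of a nonzero projection, its rank function is a nonzero nonnegative element of $N$.

For the converse, let $[f,p]\in K_0(D)$ be the class of $f\in C_c(X,\mathbb Z)$ placed on $X\times\{p\}$. Let $\epsilon_i$ be the $i$-th basis vector of $\mathbb Z^d$. If $T_i$ is injective on a compact open set $U$, then $U\times\{p\}$ and $T_i(U)\times\{p+\epsilon_i\}$ define equivalent projections. Therefore $[f,p]=[\mathscr L_if,p+\epsilon_i]$ for all $f$, and so
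$$[f-\mathscr L_if,0]=[\mathscr L_if,\epsilon_i]-[\mathscr L_if,0]\in H_\alpha.$$
A nonzero nonnegative $f\in N$ thus gives a nonzero positive class $[f,0]\in H_\alpha$. ∎

**10.2. Theorem.** *For commuting local homeomorphisms $T_1,\dots,T_d$ of a second countable, locally compact, totally disconnected Hausdorff space $X$, the following are equivalent:*

(i) *$C^*(X,T)$ embeds in an AF algebra;*

(ii) *$C^*(X,T)$ is quasidiagonal;*

(iii) *$C^*(X,T)$ is stably finite;*

(iv) *if $f_1,\dots,f_d\in C_c(X,\mathbb Z)$ and $\sum_i(f_i-\mathscr L_if_i)\ge0$, then this sum is zero.*

*Proof.* Combine (10.1) with (8.1). ∎

If $X$ is compact and some $T_i$ is surjective but not injective, then $\mathscr L_i1-1$ violates (iv). For such maps the theorem is therefore of interest on noncompact spaces, the main examples being the path spaces of higher rank graphs [17].

Let $\Lambda$ be a row-finite $d$-graph with no sources. Its coordinate matrices are $A_i(v,w)=|v\Lambda^{\epsilon_i}w|$. We write $\mathbb Z\Lambda^0$ and $\mathbb N\Lambda^0$ for the finitely supported vectors indexed by its vertices. The next result was proved in [5] for cofinal graphs, with (i) obtained there only for $d=2$.

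**10.3. Corollary.** *For every row-finite $d$-graph $\Lambda$ with no sources, the following are equivalent:*

(i) *$C^*(\Lambda)$ embeds in an AF algebra;*

(ii) *$C^*(\Lambda)$ is quasidiagonal;*

(iii) *$C^*(\Lambda)$ is stably finite;*

(iv) *$\big(\sum_{i=1}^d(1-A_i^t)\,\mathbb Z\Lambda^0\big)\cap\mathbb N\Lambda^0=\{0\}$.*

*In particular these properties do not depend on the factorization rules of $\Lambda$.*

*Proof.* By [17] we have $C^*(\Lambda)=C^*(X,T)$, where $X$ is the space of infinite paths and the $T_i$ are the shifts. It remains to compare (iv) with (10.2.iv).

For $\xi\in\mathbb Z\Lambda^0$ let $\hat\xi(x)=\xi(r(x))$, where $r(x)$ is the range of the path $x$. Since there are no sources, $\xi\mapsto\hat\xi$ is an order embedding. Moreover $\mathscr L_i\hat\xi=\widehat{A_i^t\xi}$. So (10.2.iv) implies (iv).

For $n\in\mathbb N^d$ write $\mathscr L^n=\mathscr L_1^{n_1}\cdots\mathscr L_d^{n_d}$. This operator sends the characteristic function of the cylinder of a path of degree $n$ to that of the cylinder of its source. Hence, for every $f\in C_c(X,\mathbb Z)$, the function $\mathscr L^nf$ has the form $\hat\xi$ for all large $n$.

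The operator $\mathscr L^n$ commutes with the $\mathscr L_i$, and it sends nonzero nonnegative functions to nonzero nonnegative functions. Applying it, with $n$ large, to a sum which violates (10.2.iv) produces a violation of (iv). ∎
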